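\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LC}{{\mathcal L}}
\newcommand{\OC}{{\mathcal O}}
\newcommand{\VC}{{\mathcal V}}
\newcommand{\Gf}{{\mathfrak G}}
\newcommand{\Nf}{{\mathfrak N}}
\newcommand{\Of}{{\mathfrak O}}
\newcommand{\Uf}{{\mathfrak U}}
\newcommand{\Vf}{{\mathfrak V}}
\newcommand{\Om}{\Omega}
\newcommand{\vtheta}{\vartheta}
\newcommand{\dr}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PsDO}{\psi\mathrm{DO}}
\newcommand{\Op}{\operatorname{Op}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

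\begin{document}

\title[Ray-splitting billiards]
{Stable ergodicity and quantum ergodicity\\ of ray-splitting billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On every closed Riemannian manifold of dimension at least two, arbitrarily weak jumps of the metric across a suitable hypersurface make the ray-splitting dynamics stably ergodic and the Laplacian generically quantum ergodic. All flat tori with spherical inclusions of a faster medium are quantum ergodic.
\end{abstract}

\maketitle

\section*{Introduction}

We study eigenfunctions of the Laplacian on a closed connected manifold $M$ of dimension $n\ge2$ whose metric jumps across a hypersurface $Y$. A ray which meets $Y$ splits into a reflected and a refracted ray, so the classical counterpart of the wave group is a Markov process rather than a flow. Throughout, FIO means Fourier integral operator and $\PsDO$ means pseudodifferential operator.

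Jakobson, Safarov and Strohmaier \cite{JSS} extended the quantum ergodicity theorem of \cite{Sh,Ze,CV} to such metrics, and the explicit calculus of FIOs in \cite{Sa} grew out of that work. Their theorem is conditional. To verify its hypothesis one has to control both the invariant sets of the branching dynamics and the interference of rays which separate and later recombine. Colin de Verdi\`ere's appendix to \cite{JSS} examines two hemispheres glued along the equator, but we know of no ray-splitting system whose Laplacian has been proved to be quantum ergodic.

For smooth metrics there is a stable obstruction. Near a nondegenerate integrable metric the KAM tori rule out ergodicity, and Gomes \cite{Go} showed that quantum ergodicity fails for almost all small parameters in generic Gevrey families of perturbations. Chatterjee and Galkowski \cite{CG} obtained equidistribution after an arbitrarily small random perturbation, but their perturbed operators are not differential operators.

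Our purpose is to show that this obstruction disappears as soon as the metric is allowed to jump. Given \emph{any} smooth metric $g_0$ on $M$, we construct finitely many small convex inclusions with the following properties (Theorem \ref{t:main}).
\begin{itemize}
\item
The ray-splitting dynamics is ergodic for \emph{every} piecewise smooth metric which is close to $g_0$ and makes waves faster inside the inclusions, however weak the jump.
\item
A generic metric in this open set is quantum ergodic, and so is a generic one conformal to $g_0$.
\end{itemize}
Nothing is assumed about the geodesic flow of $g_0$; it may be the round metric on a sphere. We also give examples which involve no genericity: a flat torus of any dimension with round inclusions of a faster homogeneous medium is quantum ergodic for all radii, positions and speeds (Theorem \ref{t:torus}). We do not prove that every metric in the above open set is quantum ergodic, and we do not treat an arbitrary prescribed hypersurface.

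The ergodicity comes from a cluster of $n+2$ ellipsoids. On rays close to its axis, the reflections approximate an affine group containing a lattice and two shears, and we prove that no perturbation of this group has nontrivial invariant sets. The idea of deducing stable ergodicity from the growth of covectors by means of $\PsDO$s is due to DeWitt and Dolgopyat \cite{DD}; see also \cite{BFP,DDZ}. Those papers concern diffeomorphisms of a closed manifold. Our maps are only locally defined and do not descend to a torus, so we give a different, local argument. That compositions of mirror reflections can approximate very general symplectic maps was shown by Glutsyuk \cite{Gl}. Recombination is excluded by a perturbation argument in the tradition of \cite{PS} and, for round inclusions, by a monodromy argument.

Section \ref{s:def} fixes the terminology. In Sections \ref{s:free} and \ref{s:qe} we show that generically there is no interference, and that ergodicity then implies quantum ergodicity. Section \ref{s:affine} contains the local mechanism of ergodicity, and Section \ref{s:main} the main theorems and their proofs.

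\section{Notation and definitions}\label{s:def}

Let $\Om\subset M$ be a finite union of disjoint smoothly embedded closed balls. Put $Y=\partial\Om$, $M_-=\Om$ and $M_+=\overline{M\setminus\Om}$. We write
\begin{itemize}
\item
$\Gf(\Om)$ for the space of pairs $g=(g_+,g_-)$ of smooth Riemannian metrics on $M_+$ and $M_-$, with the $C^\infty$ topology;
\item
$\Gf(\Om,g_0)$ for the subspace of pairs conformal to a smooth metric $g_0$;
\item
$S^*M$ for the set of $g$-unit covectors over $M\setminus Y$, and $\mu$ for the Liouville probability measure on it.
\end{itemize}
Both spaces of metrics are second countable Baire spaces. When comparing different metrics, we identify a unit covector with the direction of the geodesic it generates. A metric $g\in\Gf(\Om)$ is called \emph{admissible} if
\begin{enumerate}
\item[{\bf(a$_1$)}]
$\Om$ is strictly convex, that is, the second fundamental form of $Y$ is positive definite for both $g_+$ and $g_-$;
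\item[{\bf(a$_2$)}]
$g_-<g_+$ on $TY$.
\end{enumerate}
These conditions are open. In the rest of this section $g$ is admissible.

\subsection{Eigenfunctions}

Let $\Delta$ be the operator in $L^2(M,\dr V_g)$ generated by the form $\int|\nabla u|_g^2\,\dr V_g$ on $H^1(M)$. Let $\{\phi_j\}$ be an orthonormal basis with $\Delta\phi_j=\lambda_j^2\phi_j$, and let $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. We call an operator \emph{interior} if its Schwartz kernel is compactly supported in $(M\setminus Y)^2$. All symbols are classical, and $\sigma_A$ is the principal symbol of $A$.

\begin{definition}
The metric $g$ is \emph{quantum ergodic} if
$$
\lim_{\lambda\to\infty}\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}
\Bigl|(A\phi_j,\phi_j)-\int_{S^*M}\sigma_A\,\dr\mu\Bigr|^2\ =\ 0
$$
for every such basis and every interior $\PsDO$ $A$ of order zero.
\end{definition}

\subsection{Branching trajectories}

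Suppose that a unit speed geodesic arrives at $y\in Y$, and let $\zeta=(y,\eta)\in T^*Y$ be the restriction of its momentum to $T_yY$. It is continued by the unit speed geodesics which leave $y$ with the same $\zeta$. By {\bf(a$_2$)}, $|\eta|_+\le|\eta|_-$.

If $|\eta|_-<1$, there are two continuations. The reflected one has probability
$$
\varrho\ =\ \left(\frac{J\tau_+-\tau_-}{J\tau_++\tau_-}\right)^2,
\qquad\tau_\pm=(1-|\eta|_\pm^2)^{1/2},
$$
where $J>1$ is the ratio of the densities induced on $Y$ by $g_+$ and $g_-$. The refracted one has probability $1-\varrho$. Note that $0<\varrho<1$. If $|\eta|_+<1<|\eta|_-$, the ray is reflected into $M_+$ with probability one. If $|\eta|_+=1$ or $|\eta|_-=1$, the trajectory is called grazing and is not continued.

The \emph{type} $\kappa=(s_1,\dots,s_k)$ of a trajectory is the list of the sides $s_i=\pm$ into which it leaves $Y$. Let $\Phi^t_\kappa(\vtheta)$ be the position at time $t$ of the trajectory of type $\kappa$ starting from $\vtheta\in S^*M$, and let $\varrho^t_\kappa(\vtheta)>0$ be its probability. The map $\Phi^t_\kappa$ is defined on an open set, preserves $\mu$ and extends to a homogeneous canonical transformation.

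Let $\OC_t$ be the set of $\vtheta$ such that no trajectory from $\vtheta$ is grazing on $[0,t]$ or lies on $Y$ at time $t$.

\begin{lemma}\label{l:regular}
The set $\OC_t$ is open and has full measure. Each of its points gives rise to finitely many trajectories of length $t$.
\end{lemma}

\begin{proof}
By {\bf(a$_1$)}, a geodesic segment in $M_+$ with both ends on $Y$ has length at least $\ell_0>0$, where $\ell_0$ is locally uniform in $g$. So a trajectory with infinitely many segments in a finite time eventually stays in $M_-$, and its angles $\theta_k$ with $Y$ tend to zero. But a chord which leaves $Y$ at a small angle $\theta$ has length at least $c\theta$ and arrives at an angle $\theta+O(\theta^2)$. Hence $1/\theta_k=O(k)$ and the total length is infinite, a contradiction (compare \cite{Ha}).

By K\"onig's lemma, the tree of trajectories from a point of $\OC_t$ is finite. Therefore $\OC_t$ is open. Its complement lies in a countable union of hypersurfaces.
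\end{proof}

Put
$$
P_ta\ =\ \sum_\kappa\varrho^t_\kappa\cdot(a\circ\Phi^t_\kappa).
$$
At each $\zeta$ the matrix of transition probabilities from arriving to departing rays is doubly stochastic. Thus $P_t$ is a Markov semigroup preserving $\mu$, and a strongly continuous contraction semigroup in $L^2(\mu)$.

\begin{definition}
A measurable set $E\subset S^*M$ is \emph{invariant} if, for all $t$ and $\kappa$, we have $1_E\circ\Phi^t_\kappa=1_E$ almost everywhere on the domain of $\Phi^t_\kappa$. The metric $g$ is \emph{ergodic} if every invariant set has measure $0$ or $1$.
\end{definition}

By Fubini's theorem, an invariant set determines, up to null sets, a subset of any local cross-section to the rays. These subsets correspond to each other under the Poincar\'e maps along trajectories of any type. For real $f\in L^2(\mu)$,
$$
\int\sum_\kappa\varrho^t_\kappa\,|f\circ\Phi^t_\kappa-f|^2\,\dr\mu\ =\ 2\|f\|^2-2(P_tf,f).
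$$
Hence, if $g$ is ergodic, only the constants are fixed by all $P_t$.

\subsection{Free metrics}

If $|\eta|_\pm<1$, consider the geodesic which leaves $\zeta=(y,\eta)$ into $M_\pm$. If it returns to $Y$ and the first return is transversal, let $\beta_\pm(\zeta)\in T^*Y$ be the point of arrival. The maps $\beta_\pm$ are symplectic diffeomorphisms between open subsets of $T^*Y$. Their domains are open jointly in $(g,\zeta)$, and they depend smoothly on $g$. A word in the letters $\beta_+^{\pm1},\beta_-^{\pm1}$ is regarded as a composition on its natural domain.

\begin{definition}
The metric $g$ is \emph{free} if the fixed points of every nonempty reduced word form a null set.
\end{definition}

\begin{lemma}\label{l:recombine}
If $g$ is free and $\kappa\ne\kappa'$, then $\Phi^t_\kappa\ne\Phi^t_{\kappa'}$ almost everywhere on the common domain.
\end{lemma}

\begin{proof}
Both trajectories first meet $Y$ at the same point $\zeta_0(\vtheta)$. If their endpoints coincide, then so do their last segments. Thus $\kappa$ and $\kappa'$ have the same last entry, and $W\zeta_0=W'\zeta_0$, where $W$ and $W'$ are the words in $\beta_+,\beta_-$ given by the remaining entries. These words are different, so $\zeta_0$ is fixed by the nonempty reduction of $W'^{-1}W$. Since $\zeta_0$ is a submersion, the corresponding points $\vtheta$ form a null set.
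\end{proof}

\section{Generic metrics are free}\label{s:free}

\begin{proposition}\label{p:free}
The admissible metrics which are not free form a meagre subset of $\Gf(\Om)$. Those conformal to $g_0$ form a meagre subset of $\Gf(\Om,g_0)$.
\end{proposition}

\begin{proof}
We only use conformal perturbations, so one argument covers both spaces.

Let $\zeta_0,\zeta_1,\dots,\zeta_k=\zeta_0$ be the successive images of a fixed point under the letters of a nonempty reduced word $W$. Call the fixed point \emph{simple} if $\zeta_0,\dots,\zeta_{k-1}$ are distinct and $\zeta_i\ne-\zeta_j$ for all $i,j$. Here $-(y,\eta)=(y,-\eta)$.

For any word $W'$ the set $\{W'\zeta=-\zeta\}$ is null, since at a density point the differential of $W'$ would be both symplectic and antisymplectic. Moreover, every closed path contains a shortest closed subpath, whose points are distinct, and words preserve null sets. So $g$ is free provided that the simple fixed points of each $W$ form a null set.

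Let $\zeta_0$ be a simple fixed point of $W$ for a metric $g$. Each letter of $W$ corresponds to a geodesic segment. Two of these cannot coincide as oriented segments, because the $\zeta_i$ are distinct and $W$ is reduced. They cannot be opposite, because $\zeta_i\ne-\zeta_j$. Hence the segments have only finitely many intersections and self-intersections. Choose a short arc $\gamma$ of the first segment, away from $Y$, which the path meets only once.

Let $e$ be a parallel unit normal field along $\gamma$. Choose $\psi\in C_0^\infty(M\setminus Y)$ which is supported near $\gamma$, vanishes on $\gamma$ and has gradient $b(t)e(t)$ there, where $b\ge0$ is a nonzero bump function. The normal part $X$ of the variation of the first segment under $g\mapsto e^{2s\psi}g$ satisfies the Jacobi equation with right-hand side $be$, and vanishes before $\gamma$. If $X_0$ is a Jacobi field equal to $e$ at a point of $\gamma$, then $(X',X_0)-(X,X_0')$ increases across $\gamma$ by $\int b\,(e,X_0)\,\dr t$. This is positive when $\gamma$ is short. Thus the point of arrival $\zeta_1$ has a nonzero variation. The other letters are unchanged near the path, so
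$$
\partial_s W(\zeta_0;e^{2s\psi}g)\big|_{s=0}\ \ne\ 0 .
$$

By continuity, one fixed coordinate of this derivative is nonzero for all $(g',\zeta)\in\Of\times N$, where $\Of$ is an open neighbourhood of $g$ and $N$ is a compact neighbourhood of $\zeta_0$. Let $F(g')$ be the set of fixed points of $W$ in $N$. For $g'\in\Of$ and small $s$, the sets $F(e^{2s\psi}g')$ are pairwise disjoint. All but countably many of them are therefore null. On the other hand, the measure of the compact set $F(g')$ is upper semicontinuous in $g'$. It follows that, for each $l\ge1$, the metrics for which it is at least $1/l$ form a closed nowhere dense subset of $\Of$.

Countably many sets $\Of\times N$ cover all pairs consisting of a metric and a simple fixed point of $W$, and there are countably many words. This proves the proposition.
\end{proof}

\section{Quantum ergodicity of free metrics}\label{s:qe}

Let $g$ be admissible, $U(t)=e^{-it\sqrt\Delta}$, and
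$$
\langle B\rangle_\lambda\ =\ N(\lambda)^{-1}\sum_{\lambda_j\le\lambda}(B\phi_j,\phi_j).
$$
Clearly, $\langle B\rangle_\lambda\to0$ if $B$ is compact. We need the local Weyl law and the parametrix of \cite{JSS} in the following form. The standing assumption of that paper, that almost all trajectories are defined for all times, holds by Lemma \ref{l:regular}.
\begin{enumerate}
\item[{\bf(b$_1$)}]
Let $V$ be an interior FIO of order zero associated with a homogeneous canonical transformation $\Phi$. If $V$ is a $\PsDO$, then $\langle V\rangle_\lambda\to\int\sigma_V\,\dr\mu$. If the fixed points of $\Phi$ form a null set, then $\langle V\rangle_\lambda\to0$.
\item[{\bf(b$_2$)}]
Let $Q$ be an interior $\PsDO$ of order zero with conic support in the cone over $\OC_t$. Modulo a compact operator, $U(t)Q$ is a finite sum of interior FIOs $V_\kappa$ of order zero associated with $\Phi^t_\kappa$, and $|\sigma_{V_\kappa}|^2=\varrho^t_\kappa\,|\sigma_Q|^2$.
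\end{enumerate}
Symbols of FIOs are normalized as in \cite{Sa}, so that $V^*V$ has principal symbol $|\sigma_V|^2$.

The next statement is essentially the theorem of \cite{JSS} in the absence of interference. We include the proof because our definition of ergodicity is a different one.

\begin{proposition}\label{p:qe}
An admissible metric which is free and ergodic is quantum ergodic.
\end{proposition}

\begin{proof}
It suffices to consider self-adjoint $A$. Put $a=\sigma_A$, $\bar a=\int a\,\dr\mu$ and $A(t)=U(-t)AU(t)$. We first show that
\begin{equation}\label{correlation}
\langle A\,A(t)\rangle_\lambda\ \to\ (P_ta,a)_{L^2(\mu)},\qquad t>0.
\end{equation}
By Lemma \ref{l:regular}, there is a $Q$ as in {\bf(b$_2$)} with $0\le\sigma_Q\le1$ and $\|1-\sigma_Q\|_{L^2}<\eps$. By {\bf(b$_1$)}, the average of $\|(I-Q)\phi_j\|^2$ tends to a limit smaller than $\eps^2$. So, if we replace $\phi_j$ with $Q\phi_j$ on the right-hand side of
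$$
(A\,A(t)\phi_j,\phi_j)\ =\ (AU(t)\phi_j,U(t)A\phi_j),
$$
the average changes by $O(\eps)$ for large $\lambda$. Since $[A,Q]$ is compact, the new average equals
$$
\sum_{\kappa,\kappa'}\langle AV_{\kappa'}^*AV_\kappa\rangle_\lambda\ +\ o(1).
$$
By \cite[Theorem 4.1]{Sa}, each operator here is a FIO associated with $(\Phi^t_{\kappa'})^{-1}\circ\Phi^t_\kappa$. The terms with $\kappa\ne\kappa'$ tend to zero by Lemma \ref{l:recombine} and {\bf(b$_1$)}. By \cite[Corollary 4.4]{Sa}, the operator $V_\kappa^*AV_\kappa$ is a $\PsDO$ with principal symbol $\varrho^t_\kappa\,\sigma_Q^2\cdot(a\circ\Phi^t_\kappa)$. Hence the sum tends to $\int\sigma_Q^2\,a\,P_ta\,\dr\mu$. Letting $\eps\to0$, we obtain \eqref{correlation}.

Now let $A_T=T^{-1}\int_0^TA(t)\,\dr t$. As $\phi_j$ is an eigenfunction,
$$
|(A\phi_j,\phi_j)-\bar a|^2\le\|(A_T-\bar a)\phi_j\|^2,\qquad
(A(t)\phi_j,A(s)\phi_j)=(A\,A(t-s)\phi_j,\phi_j).
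$$
By \eqref{correlation} and dominated convergence, the upper limit of the averages of $|(A\phi_j,\phi_j)-\bar a|^2$ is at most
$$
T^{-2}\int_0^T\!\!\int_0^T(P_{|t-s|}a,a)\,\dr t\,\dr s\ -\ \bar a^2 .
$$
This tends to zero as $T\to\infty$ by the mean ergodic theorem.
\end{proof}

\section{Perturbations of an affine group}\label{s:affine}

\subsection{Invariant sets}

Let $d=2n-2$. We write points of $\R^d$ as $z=(q,p)$ with $q,p\in\R^{n-1}$, and put
$$
S_1(q,p)=(q+2p,\,p),\qquad S_2(q,p)=(q,\,p+2q).
$$

\begin{definition}
An invertible affine map $F$ is a \emph{limit symmetry} of a sequence of measurable functions $f_k:\R^d\to\{0,1\}$ if, for every closed ball, there are smooth maps $F_k\to F$ in $C^\infty$ on this ball such that $f_k\circ F_k=f_k$ almost everywhere on it for all large $k$.
\end{definition}

For large $k$ the maps $F_k$ are diffeomorphisms onto their images, so the limit symmetries form a group.

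\begin{proposition}\label{p:affine}
Suppose that $S_1$, $S_2$ and the translations by $4\Z^d$ are limit symmetries of $\{f_k\}$. Then, for all large $k$, the function $f_k$ is almost everywhere constant on the unit ball.
\end{proposition}

\begin{proof}
Passing to a subsequence, assume that no $f_k$ is constant on the unit ball. Take real functions $\chi\in C_0^\infty(\R^d)$ and $\psi\in C_0^\infty(\R^d\setminus\{0\})$ such that $\chi=1$ on $[-3,3]^d$ and $\sum_{i\in\Z}\psi^2(2^{-i}\xi)=1$ for $\xi\ne0$. Put
$$
m_k(i)\ =\ \|\psi(2^{-i}D)(\chi f_k)\|_{L^2}^2,\qquad i\ge0 .
$$
Then $m_k(i)\to0$ as $i\to\infty$. A nonconstant function on a ball with values in $\{0,1\}$ does not belong to $H^1$. Hence $\sum_i4^im_k(i)=\infty$, and $16^im_k(i)$ is unbounded.

For a given $I$, let $j$ be an index at which $16^{\min(i,I)}m_k(i)$ is maximal. As $I\to\infty$ the maximum tends to infinity, and therefore so does $j$. Taking $I$ large, we obtain $j=j_k\ge k$ such that
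\begin{equation}\label{peak}
m_k(j)\ge16^{-j},\qquad
m_k(i)\le16^{\max(j-i,\,0)}\,m_k(j)\quad\text{for all }i\ge0 .
\end{equation}
Put $h=2^{-j_k}$ and $u_k=m_k(j_k)^{-1/2}f_k$. Then $|u_k|\le h^{-2}$, so the $O(h^\infty)$ remainders of the semiclassical calculus \cite{Zw} are negligible when applied to $u_k$.

For $a\in C_0^\infty(\R^d\times(\R^d\setminus\{0\}))$, let $\Op_h(a)$ be a semiclassical quantization of $a$ with compactly supported kernel. If $F$ is a limit symmetry, the change of variables formula gives
\begin{equation}\label{change}
\Op_h(a)u_k\ =\ \Op_h(a)(u_k\circ F_k)\ =\ (\Op_h(a_k)u_k)\circ F_k+O(h^\infty).
\end{equation}
Here $a_k\to a\circ\tilde F^{-1}$ in $C_0^\infty(\R^d\times(\R^d\setminus\{0\}))$, and $\tilde F$ is the cotangent lift of $F$.

We claim that $\|\Op_h(a)u_k\|_{L^2}$ is bounded, uniformly for $a$ in bounded sets of test functions. If $a$ is supported over the cube $(-3,3)^d$, then, up to $O(h^\infty)$, the function $\Op_h(a)u_k$ is a sum of boundedly many terms $\Op_h(a)\psi^2(2^{-i}hD)\chi u_k$ with bounded $|i|$. These are bounded by \eqref{peak}. A general $a$ is a finite sum of symbols which translations from $4\Z^d$ move over that cube, and \eqref{change} proves the claim.

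Consequently, along a subsequence,
$$
(\Op_h(a)u_k,u_k)\ \to\ \int a\,\dr\nu
$$
for all $a$, where $\nu$ is a nonnegative Radon measure on $\R^d\times(\R^d\setminus\{0\})$; see \cite[Chapter 5]{Zw}. By \eqref{change}, it is invariant under the lifts of all volume-preserving limit symmetries. Also,
\begin{equation}\label{shells}
\int\chi^2(z)\,\psi^2(2^{-i}\xi)\,\dr\nu\ =\ \lim_k\frac{m_k(j_k+i)}{m_k(j_k)} .
\end{equation}
This limit equals $1$ for $i=0$ and is at most $1$ for $i>0$.

Define a Radon measure on $\R^d\setminus\{0\}$ by $\bar\nu(B)=\nu([-2,2)^d\times B)$. Since $\nu$ is nonzero and periodic, $\bar\nu\ne0$. By \eqref{shells}, for every $c>0$,
\begin{equation}\label{log}
\bar\nu\{c\le|\xi|\le L\}\ =\ O(\log L),\qquad L\to\infty .
\end{equation}
The maps $S_1$ and $S_2$ preserve the lattice $4\Z^d$. Therefore $\bar\nu$ is invariant under their transposes
$$
(\xi',\xi'')\mapsto(\xi',\,\xi''+2\xi'),\qquad(\xi',\xi'')\mapsto(\xi'+2\xi'',\,\xi'').
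$$
Let $(\xi_0',\xi_0'')$ be a point in the support of $\bar\nu$. By symmetry we may assume that $\xi_0'\ne0$. Let $B$ be the ball of radius $|\xi_0'|/4$ about this point. Its images under the first $L$ powers of the first map are disjoint, have the same measure $\bar\nu(B)>0$, and lie in $\{c\le|\xi|\le CL\}$. For large $L$ this contradicts \eqref{log}.
\end{proof}

\subsection{A cluster of ellipsoids}

\begin{lemma}\label{l:cluster}
Let $B\subset\R^n$ be the closed unit ball. There exist
\begin{itemize}
\item a union $K$ of $n+2$ disjoint solid ellipsoids in the interior of $B$,
\item a nonempty open set $\VC$ of directions over the interior of $B\setminus K$,
\item an open $C^\infty$ neighbourhood $\Vf$ of the Euclidean metric among the metrics on $B$ with a jump across $\partial K$,
\end{itemize}
with the following property. If $g\in\Vf$ is admissible and $E$ is invariant along the trajectories which stay in $B$, then $1_E$ is almost everywhere constant on $\VC$.
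\end{lemma}

\begin{proof}
By scaling, we may allow $B$ to have any radius. Write points of $\R^n$ as $(y,t)$ with $y\in\R^{n-1}$, and let $e_1,\dots,e_{n-1}$ be the standard basis of $\R^{n-1}$. For $0<\delta<1/4$ and $j=0,\dots,n+1$, put
$$
K_j=\bigl\{\,16\,(t-j-\tfrac14-\delta\,a_j\cdot y)^2+4b_j|y|^2\le1\,\bigr\},
$$
where $a_0=a_1=a_2=0$, $a_{l+2}=e_l$, $b_0=1$, and $b_j=\delta$ for $j\ge1$. These ellipsoids are disjoint. Near the $t$-axis, the lower face of $K_j$ is the graph
$$
t\ =\ j+\delta\,a_j\cdot y+\tfrac12b_j|y|^2+O(|y|^4).
$$
Let $B$ be a large ball containing all $K_j$ and the point $(0,-2)$ in its interior.

Give the line $y=\delta(q+tp)$ the coordinates $z=(q,p)$. A direction at a point of the plane $t=-1$ is described by the coordinates of its line and by whether it points up or down. Let $\VC$ be the set of upward directions at points with $|t+1|<1/2$ whose lines satisfy $|z|<1/2$.

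Consider the trajectory which starts upwards from the plane $t=-1$, is reflected at the lower face of $K_j$, is refracted at all other crossings, and returns to that plane. It defines a map $T_j^{\delta,g}$ in the coordinates $z$. For a given compact set of $z$ and small $\delta$, all crossings are transversal. The map is then defined for $g$ close to the Euclidean metric and depends continuously on $g$ in the $C^\infty$ topology.

For the Euclidean metric the refractions are trivial. To first order, reflection in a nearly horizontal graph $t=\varphi(y)$ changes the slope $\dr y/\dr t$ to $-\dr y/\dr t-2\nabla\varphi$. Hence, as $\delta\to0$, the Euclidean maps converge in $C^\infty$ on compact sets to the affine involutions
\begin{align*}
T_0(q,p)&=(q,\,-p-2q),\\
T_j(q,p)&=(q+2jp+2ja_j,\,-p-2a_j),\qquad j\ge1 .
\end{align*}

Suppose that no neighbourhood $\Vf$ works for any $\delta=1/k$. Then there are admissible metrics $g_k$ and invariant sets $E_k$ such that $1_{E_k}$ is not constant on $\VC$. For each $k$ we can take $g_k$ as close to the Euclidean metric as we wish. So we may assume that $T_j^{1/k,g_k}\to T_j$ in $C^\infty$ on compact sets, and that the geodesics through $\VC$ cross the plane $t=-1$ with $|z|<1$.

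Let $f_k$ and $f_k'$ be the indicator functions induced by $E_k$ on the upward and downward directions over this plane, extended by zero to $\R^d$. Then $f_k$ is not constant on the unit ball, and $f_k=f_k'\circ T_j^{1/k,g_k}$ for every $j$. It follows that the group $G$ of limit symmetries of $\{f_k\}$ contains all products $T_iT_j$.

For $t\in\Z$, put $L_t(q,p)=(q+2tp,-p)$. Then $T_1=L_1$, $T_2=L_2$ and $L_sL_t=S_1^{t-s}$. Thus $S_1\in G$, and $L_tT_j=S_1^{1-t}T_1T_j\in G$ for all $t$ and $j$. In particular, $G$ contains $L_0T_0=S_2$. For $j=l+2$ it contains $L_jT_j$, which is the translation by $v=(-2je_l,2e_l)$. Conjugating by $S_1$, we see that it contains the translation by $S_1v-v=(4e_l,0)$, and hence the translation by $2v+j(4e_l,0)=(0,4e_l)$. This contradicts Proposition \ref{p:affine}.
\end{proof}

\section{Quantum ergodic metrics}\label{s:main}

\subsection{Main results}

\begin{theorem}\label{t:main}
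Let $g_0$ be a smooth Riemannian metric on a closed connected manifold $M$ of dimension $n\ge2$, and let $\eps>0$. There exist a set $\Om$ of volume less than $\eps$ and an open neighbourhood $\Nf$ of $g_0$ in $\Gf(\Om)$, consisting of metrics which satisfy {\bf(a$_1$)}, such that the open set
$$
\Uf\ =\ \{g\in\Nf\mid g_-<g_+\text{ on }TY\}
$$
has the following properties:
\begin{enumerate}
\item[(1)] every $g\in\Uf$ is ergodic;
\item[(2)] the quantum ergodic metrics are residual in $\Uf$;
\item[(3)] the quantum ergodic metrics are residual in $\Uf\cap\Gf(\Om,g_0)$.
\end{enumerate}
\end{theorem}

For small $s>0$, the metric equal to $g_0$ on $M_+$ and to $(1-s)g_0$ on $M_-$ belongs to $\Uf\cap\Gf(\Om,g_0)$. Together with the usual diagonal argument, this gives

\begin{corollary}
Every smooth metric $g_0$ on $M$ is a limit in $\Gf(\Om)$, and in particular a uniform limit, of quantum ergodic metrics conformal to $g_0$. For each of these metrics, every orthonormal basis of eigenfunctions has a subsequence of density one along which $|\phi_j|^2\,\dr V_g$ converges weakly to the normalized volume.
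\end{corollary}

\begin{theorem}\label{t:torus}
Let $M=\R^n/\Lambda$ be a flat torus, $n\ge2$, and let $\Om$ be a nonempty finite union of disjoint closed round balls. Let $g_+$ be the flat metric. On each ball, let $g_-$ be the flat metric multiplied by a constant $\nu^2$, where $\nu\in(0,1)$ may depend on the ball. Then $g$ is ergodic, free and quantum ergodic.
\end{theorem}

\begin{remark}
The direction of the jump matters. If $\nu>1$, the rays inside the ball which are nearly tangent to its boundary are totally reflected forever. They form an invariant set of positive measure.
\end{remark}

\subsection{Proof of Theorem \ref{t:main}}

Let $B$, $K$, $\VC$ and $\Vf$ be as in Lemma \ref{l:cluster}. Let $\ell$ be half the injectivity radius of $g_0$.

\subsubsection{Step 1}

For an orthonormal frame $e$ at a point $x\in M$ and a small $r>0$, define $\iota:B\to M$ by $\iota(w)=\exp_x(r\,ew)$. We use the same letter for the induced map of directions. As $r\to0$, the metrics $r^{-2}\iota^*g_0$ tend to the Euclidean metric in $C^\infty$, uniformly in $(x,e)$. So, for small $r$, they belong to $\Vf$ and $\iota(K)$ is strictly convex.

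We claim that, for small $r$, there are finitely many such maps $\iota_i$ whose images are disjoint and have total volume less than $\eps$, and such that
\begin{enumerate}
\item[\bf(C)]
every $g_0$-geodesic of length $\ell$ passes through one of the sets $\VC_i=\iota_i(\VC)$.
\end{enumerate}
Take a Poisson process on the frame bundle with constant intensity $r^{1-n}\log^2r$. Keep the frames whose base points are at distance at least $3r$ from all other base points. Their images $\iota(B)$ are disjoint and, with probability tending to one, have total volume $O(r\log^2r)$.

Fix a nonempty open set $\VC'$ with compact closure in $\VC$, and a geodesic $\gamma$ of length $\ell$. There are at least $c/r$ disjoint balls of radius $4r$ with centres $\gamma(t_l)$. The frames for which $\dot\gamma(t_l)\in\iota(\VC')$ form a set of measure at least $cr^n$, and their base points lie within $r$ of $\gamma(t_l)$. The expected number of frames over the $l$th ball tends to zero. Therefore, with probability at least $cr\log^2r$, there is exactly one frame over that ball and it belongs to this set. Such a frame is kept.

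These events are independent for different $l$. Thus $\gamma$ misses all the sets $\iota_i(\VC')$ with probability at most $\exp(-c\log^2r)$. An $r^2$-net in the unit tangent bundle has $O(r^{2-4n})$ points. Hence, with probability tending to one, each geodesic starting from the net passes through some $\iota_i(\VC')$. Any other geodesic stays within $O(r^2)$ of one of these, which is $O(r)$ in the rescaled coordinates. For small $r$ it passes through $\VC_i$. The claim follows.

Fix such $r$ and $\iota_i$, and put $\Om=\bigcup_i\iota_i(K)$. From now on $g\in\Gf(\Om)$ satisfies {\bf(a$_2$)} and is so close to $g_0$ that {\bf(a$_1$)} holds and $r^{-2}\iota_i^*g\in\Vf$ for all $i$.

\subsubsection{Step 2}

Let $\delta$ be the $C^2$ distance between $g$ and $g_0$ on $M_\pm$. For almost every $\vtheta$, consider the trajectory from $\vtheta$ which is refracted whenever this is possible. Each of its segments in $M_-$ is followed by a segment in $M_+$. By the bound $\ell_0$ from the proof of Lemma \ref{l:regular}, the number of its encounters with $Y$ on $[0,\ell]$ is bounded independently of $\vtheta$ and $g$.

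We have $|\eta|_-^2-|\eta|_+^2=O(\delta)$ at every encounter. Hence $|\tau_+-\tau_-|=O(\sqrt\delta)$ at a refraction, and $\tau_+=O(\sqrt\delta)$ at a total reflection. In either case the direction changes by $O(\sqrt\delta)$. Between the encounters, the geodesic equation differs from that of $g_0$ by $O(\delta)$. By Gronwall's inequality, on $[0,\ell]$ the trajectory stays within $O(\sqrt\delta)$ of the $g_0$-geodesic from $\vtheta$, uniformly in $\vtheta$.

\subsubsection{Step 3}

Let $O_i$ be the set of directions whose $g_0$-geodesics pass through $\VC_i$ during the time $[0,\ell]$. By {\bf(C)}, these open sets cover the compact bundle of directions over $M$. Choose an open cover $\{O_i'\}$ with $\overline{O_i'}\subset O_i$. The $g_0$-geodesics from $\overline{O_i'}$ pass through a fixed compact subset of $\VC_i$. By Step 2, there is an open neighbourhood $\Nf$ of $g_0$ such that, for all $g\in\Uf$ and all $i$, almost every point of $O_i'$ has a trajectory which lies in $\VC_i$ at some rational time.

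Let $g\in\Uf$, and let $E$ be invariant. By Lemma \ref{l:cluster}, $1_E$ equals a constant $c_i$ almost everywhere on $\VC_i$. By invariance, $1_E=c_i$ almost everywhere on $O_i'$. The bundle of directions is connected, since $M$ is connected and $n\ge2$. Therefore all the $c_i$ coincide, which proves (1). Parts (2) and (3) follow from (1) and Propositions \ref{p:free} and \ref{p:qe}. \qed

\subsection{Proof of Theorem \ref{t:torus}}

The metric is admissible. By Proposition \ref{p:qe}, it suffices to show that it is ergodic and free.

\subsubsection{Step 1}

The trajectories in $M_+$ which are always reflected form the billiard flow on a flat torus with disjoint spherical scatterers. This flow is ergodic; see \cite{Si} for $n=2$ and \cite{SC,BCST} for all $n$. So the indicator function of an invariant set is almost everywhere constant over $M_+$. Every ray in $M_-$ reaches $Y$ and has a refracted continuation in $M_+$. Hence $g$ is ergodic.

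\subsubsection{Step 2}

Lift the balls to $\R^n$. Let an oriented line meet a ball of radius $r$ and pass at distance $p$ from its centre. Put
$$
\alpha=\arccos(p/r),\qquad\alpha'=\arccos(p/\nu r).
$$
By a \emph{rotation} of the line we mean a rotation about the centre in the plane containing the line, the angle being measured in the direction of motion. Reflection rotates the line through $-2\alpha$, and $\beta_-$ rotates $\zeta$ through $2\alpha'$. In particular, the fixed points of a nonzero power of $\beta_-$ form a null set.

Suppose that $g$ is not free. After conjugation, a word with a fixed set of positive measure takes the form
$$
\beta_-^{m_k}\beta_+^{\epsilon_k}\cdots\beta_-^{m_1}\beta_+^{\epsilon_1},\qquad k\ge1,\quad\epsilon_i=\pm1,\quad m_i\in\Z,
$$
where $m_i\ne0$ whenever $\epsilon_i\ne\epsilon_{i+1}$, and $\epsilon_{k+1}=\epsilon_1$. Lift the path of a fixed point to $\R^n$. Let $\ell_0,\dots,\ell_k$ be the lines carrying its successive outer segments, oriented as rays, so that $\ell_k$ is a lattice translate of $\ell_0$. Then $\ell_i$ is obtained from $\ell_{i-1}$ by the rotation $R_i$ about the centre $c_i$ of a ball through the angle
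$$
\theta_i=2e_i\alpha_i+2m_i\alpha_i',\qquad e_i=-(\epsilon_i+\epsilon_{i+1})/2,\qquad(e_i,m_i)\ne(0,0).
$$
Since an outer segment joins different balls, $c_i\ne c_{i+1}$. There are countably many possible sequences of centres. So, for one of them and one $\gamma\in\Lambda$,
\begin{equation}\label{loop}
R_k\cdots R_1\,\ell_0\ =\ \ell_0+\gamma
\end{equation}
for a set of lines $\ell_0$ of positive measure.

\subsubsection{Step 3}

The complex oriented lines form the smooth irreducible variety
$$
\LC=\{(v,x)\in\C^n\times\C^n\mid v\cdot v=1,\ x\cdot v=0\}.
$$
For $c\in\R^n$, let $q$ be the component of $x-c$ orthogonal to $v$, and put $u_c=q\cdot q=p^2$. The rotation through $\theta$ about $c$ preserves $u_c$ and is given by
$$
(v,q)\ \mapsto\ (v\cos\theta-q\,p^{-1}\sin\theta,\ \ q\cos\theta+v\,p\sin\theta).
$$
Write $u_i=u_{c_i}$. For $\theta=\theta_i$, the coefficients in this formula are polynomials in $u_i$ and in the square roots of one or two \emph{radicands}. These are $r_i^2-u_i$ if $e_i\ne0$, and $\nu_i^2r_i^2-u_i$ if $m_i\ne0$. Where the radicands do not vanish, each branch of $R_i$ is a local biholomorphism.

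Changing the sign of one root composes $R_i$ with a rotation about $c_i$ through an angle $4m\arccos(p/\rho)$, where $m$ is a nonzero integer and $\rho>0$. We call such a two-valued map a \emph{twist} about $c_i$.

Let $c\ne c'$ be real points, and let $H$ be an irreducible component of a level set of $u_{c'}$. We claim that
\begin{enumerate}
\item[(i)] $u_c$ is not constant on $H$;
\item[(ii)] if $\Theta$ is a branch of a twist about $c$, then $u_{c'}\circ\Theta$ is not constant on any open piece of $H$.
\end{enumerate}
Indeed, $H$ is invariant under the connected group $SO(n,\C)$ acting about $c'$. If the level is zero, it is also invariant under dilations about $c'$. Fix a real plane through $c$ and $c'$. In either case $H$ contains the curve $\Gamma$ of all lines in the complexification of this plane at some fixed signed distance $p'$ from $c'$. On $\Gamma$, the signed distance $p$ from $c$ satisfies
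$$
p+D\cos\varphi=p',\qquad D=|c-c'|,
$$
where $\varphi$ is the angle giving the direction of the line. This proves (i).

If (ii) fails, then $u_{c'}\circ\Theta$ is constant on an irreducible component of the double cover of $H$ on which the twist is defined. This component is finite over $H$ and so maps onto it. Hence $p+D\cos(\varphi+\theta)$ is also constant along a branch over $\Gamma$, where $\theta=\pm4m\arccos(p/\rho)$. Let $p\to\infty$. Each of $|e^{i\varphi}|$ and $|e^{i(\varphi+\theta)}|$ is of order $|p|$ or $|p|^{-1}$. But their ratio $|e^{i\theta}|$ is of order $|p|^{4m}$ or $|p|^{-4m}$. This contradiction proves (ii).

\subsubsection{Step 4}

Let $Z_j$ be the variety whose points consist of a line $\ell_0\in\LC$ and values of all the square roots entering $R_1,\dots,R_j$. It is a tower of double covers over $Z_0=\LC$, and $\ell_0,\dots,\ell_j$ are regular maps on it. We show by induction that $Z_j$ is irreducible.

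Assume this for $Z_{j-1}$, and take a radicand $\rho^2-u_j$ of $R_j$. It has a simple zero along each component of its zero set in $\LC$, because $\rho\ne0$. Let $H_{j-1}$ be a small connected smooth piece of that zero set. If $j>1$, then $u_{j-1}$ is not constant on $H_{j-1}$ by (i).

Suppose that we have a piece of hypersurface $H_i$ on which $u_i$ is not constant. Shrinking it, we may assume that the radicands of $R_i$ do not vanish there. Two of its preimages under the branches of $R_i$ differ by a twist about $c_i$. If $i>1$, then by (ii) the function $u_{i-1}$ is nonconstant on at least one of them; call it $H_{i-1}$. If $i=1$, take either preimage as $H_0$.

Descending in this way, we obtain a point of $Z_{j-1}$ at which none of the square roots vanishes and $\ell_{j-1}\in H_{j-1}$. Near this point the map $\ell_{j-1}$ is a local biholomorphism. So $\rho^2-u_j$ has a simple zero along a hypersurface in $Z_{j-1}$, while the other radicand of $R_j$, if there is one, does not vanish there. Since this applies to each radicand, neither the radicands of $R_j$ nor their product are squares in the function field of $Z_{j-1}$. Therefore $Z_j$ is irreducible.

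\subsubsection{Step 5}

A proper closed subvariety of $Z_k$ projects onto a proper closed subvariety of $\LC$, which contains only a null set of real lines. Hence \eqref{loop} holds identically on $Z_k$. However, changing the sign of a square root in $R_k$ leaves $\ell_0$ unchanged and moves $\ell_k$ by a twist, which is not the identity. This contradiction shows that $g$ is free. \qed

\end{document}
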